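\documentclass[12pt]{scrartcl}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{tikz-cd}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\gen}[1]{\langle#1\rangle}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\dist}{dist}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\begin{document}
\title{Ritt's theorems for rational functions and non-real
  decompositions of real functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
  We extend Ritt's decomposition theorems from polynomials to complex
  rational functions: apart from identities of bounded degree, five
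  kinds of identities suffice to pass between any two complete
  decompositions. In large degree we also determine the non-real
  decompositions of real rational functions, and the invariant Jordan
  curves which they produce.
\end{abstract}

\section{Introduction}
We write $\hat\CC=\CC\cup\{\infty\}$ and $\hat\RR=\RR\cup\{\infty\}$.
Rational functions are non-constant and have complex coefficients. A
\emph{complete decomposition} of $h\in\CC(z)$ expresses $h$ as a
composition of indecomposable functions of degree $\ge2$. We identify
two decompositions if they differ by inserting
$\lambda\circ\lambda^{-1}$ between factors, with $\lambda$ linear
fractional. By L\"uroth's theorem, complete decompositions correspond
to maximal chains of fields between $\CC(h)$ and $\CC(z)$.

In 1922 Ritt \cite{Ritt} proved that any two complete decompositions
of a polynomial are connected by repeated use of identities
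\begin{equation}\label{e:main}
A\circ X=B\circ Y
\end{equation}
of just two kinds. Up to linear changes they are
$z^n\circ z^rR(z^n)=z^rR(z)^n\circ z^n$, and
$T_n\circ T_m=T_m\circ T_n$ for Chebyshev polynomials. For rational
functions not even the number of factors is an invariant, see
\cite{MP}.

Another difference appears over the reals. Decompositions of real
polynomials are essentially real, but $f\circ g$ can be a real rational
function although $g(\hat\RR)$ lies in no circle. The curve
$g(\hat\RR)$ is then invariant under $g\circ f$. Eremenko
\cite{Eremenko} proposed this construction in connection with Fatou's
problem on invariant analytic curves. M\"uller \cite{Mueller} used
isogenies to show that it yields Jordan curves, and asked about nothing
other than \eqref{e:main} in a special case: $f\circ g$ is real if and
only if $f\circ g=\bar f\circ\bar g$.
\begin{Question}
\begin{itemize}
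\item[(a)] Which identities are needed to connect all complete
  decompositions of a rational function?
\item[(b)] Are there non-real decompositions of real rational
  functions, or Jordan curves $g(\hat\RR)$, of other kinds than those
  in \cite{Mueller}?
\end{itemize}
\end{Question}
Pakovich \cite{PakLaurent} and Zieve \cite{Zieve} answered (a) for
functions with at most two poles. For \eqref{e:main} with polynomials
$A$ and $B$ see \cite{AZ} and \cite{BKN}. Irreducible curves
$A(x)=B(y)$ are treated by Pakovich \cite{PakZero} when $A$ is fixed
and $\deg B$ is large, and by Kallal, Lipman and Wang \cite{KLW} in
large degree. In general, however, $(X,Y)$ parametrizes only a
component of this curve, and it is this possibility which has to be
controlled. For recent work related to (b) see \cite{Sun}.

We answer both questions up to functions of bounded degree. Two
solutions of \eqref{e:main} are \emph{equivalent} if they differ by
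linear fractional changes of coordinates and possibly an exchange of
the two sides; the same word is used for longer identities and for
single functions. A rational function $A$ is \emph{flat} if the Galois
closure of $\CC(z)/\CC(A)$ has genus at most $1$. These functions are
described in \cite{PakFlat}; they include $z^n$, $T_n$ and the Latt\`es
maps. There are two known sources of solutions.
\begin{Definition}
  Let $Q$ be a finite group of automorphisms of a compact Riemann
  surface $S$, with subgroups $U$ and $Q'$. Let $Q'$ also act on a
  compact Riemann surface $S'$, and let $S'\to S$ be a non-constant
  holomorphic map which commutes with $Q'$. It induces a diagram
\[
\begin{tikzcd}
S'/(Q'\cap U) \arrow{r}{X}\arrow{d}{Y} & S/U \arrow{d}{A}\\
S'/Q' \arrow{r}{B} & S/Q
\end{tikzcd}
\]
  which is a solution of \eqref{e:main} if $S'/(Q'\cap U)$ has genus
  $0$. We call the solution \emph{equivariant} if $S$ and $S'$ have
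  genus at most $1$, or if $S=\hat\CC$ and $Q=Q'$ is $S_4$ or $A_5$.
\end{Definition}
Ritt's identities come from cyclic and dihedral groups $Q$. The second
source is due to Avanzi and Zannier \cite{AZ}. In the whole paper $F$
denotes a polynomial
\[
F(z)=z^a(1-z)^b\quad\text{with coprime positive integers $a,b$}.
\]
For $\gamma\in\CC^*$ pick $\alpha$ with $\alpha^a=\gamma$. Then
$F\circ X_\gamma=\gamma F\circ Y_\gamma$, where
\begin{equation}\label{e:AZ}
Y_\gamma=\frac{1-z^a}{1-\alpha z^{a+b}},\qquad
X_\gamma=\alpha z^b\,Y_\gamma .
\end{equation}
If $\gamma=\pm1$, then an involution of $\CC(z)$ exchanges $X_\gamma$
and $Y_\gamma$. Let $J_\gamma$ generate its fixed field.

Our main result is
\begin{Theorem}\label{T:Ritt}
  There is an absolute constant $d$ such that any two complete
  decompositions of a rational function are connected by finitely many
  substitutions of consecutive factors, each of which is equivalent to
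  one of the following identities in indecomposable functions. Here
  $n=\deg F$.
  \begin{itemize}
  \item[(a)] An identity whose sides have degree at most $d$.
  \item[(b)] An equivariant solution $A\circ X=B\circ Y$, where the
    degrees of $A,X$ are those of $B,Y$ up to order.
  \item[(c)] $F\circ X_\gamma=\gamma F\circ Y_\gamma$. On both sides
    the degrees are $(n,n)$ if $\gamma\ne1$, and $(n,n-1)$ if
    $\gamma=1$.
  \item[(d)] $F\circ X_1=B\circ J_1$, with degrees $(n,n-1)$ and
    $(\binom n2,2)$.
  \item[(e)] $z^2\circ F\circ X_{-1}=B\circ J_{-1}$, with degrees
    $(2,n,n)$ and $(n^2,2)$.
  \item[(f)] An identity with degrees $(q,p,p)$ and $(p^2,q)$, where
    $p$ is a prime, $q\in\{2,3\}$, and the composite has a Galois
    closure of genus $1$.
  \end{itemize}
\end{Theorem}
Thus the relations in the semigroup $(\CC(z),\circ)$ are known up to
finitely many algebraic families. For instance, if $\deg h$ has no
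prime divisor $\le d$ (we take $d\ge3$), then only (b) and (c) can
occur. In this case Ritt's first theorem survives: all complete
decompositions of $h$ have the same degrees, up to order.

The next result does not assume indecomposability. A solution of
\eqref{e:main} is \emph{minimal} if $\CC(X,Y)=\CC(z)$ and
$\CC(X)\cap\CC(Y)=\CC(A\circ X)$. Every solution becomes minimal after
removing a common right factor of $X,Y$ and a common left factor of
$A,B$.
\begin{Theorem}\label{T:min}
  There is an absolute constant $d$ such that every minimal solution
  of \eqref{e:main} with $\deg X>d$ and $\deg Y>d$ is equivalent to an
  equivariant solution or to $F\circ X_\gamma=\gamma F\circ Y_\gamma$.
\end{Theorem}
In question (b) we may assume that $g$ has no real right factor of
degree $\ge2$, because such a factor can be cancelled from $f\circ g$.
\begin{Theorem}\label{T:real}
  There is an absolute constant $d$ with the following property.
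  Suppose that $f\circ g\in\RR(z)$, that $\deg g>d$, and that $g$ has no
  real right factor of degree $\ge2$. Then one of the following holds.
  \begin{itemize}
  \item[(a)] $g\circ\theta_0=\theta_1$, where
    $\theta_i:\CC\to\CC/\Delta_i=\hat\CC$ are the quotient maps of plane
    crystallographic groups $\Delta_0<\Delta_1$. The curve
    $g(\hat\RR)$ is the image under $\theta_1$ of finitely many
    straight lines.
  \item[(b)] $g=\lambda\circ\frac{1-\zeta z^k}{1-\zeta z^n}\circ\mu$,
    where $\abs\zeta=1$, $0<k<n$, $\gcd(k,n)=1$, and $\lambda,\mu$ are
    linear fractional with $\mu(\hat\RR)$ the unit circle.
  \end{itemize}
  If $g$ is injective on $\hat\RR$, then (a) holds, and
  $\theta_0,\theta_1$ are Weierstrass $\wp$-functions up to linear
  fractional changes. So $g$ is induced by an isogeny, and the Jordan
  curve $g(\hat\RR)$ is the $\wp$-image of a single line.
\end{Theorem}
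The functions in (b) form the last series of examples in
\cite{Mueller}, and the final assertion shows that the elliptic curves
used there cannot be avoided in large degree. We do not compute a value
for $d$, and we do not list the exceptions of small degree.

The classification of finite simple groups is not used. The proofs rest
instead on the following isoperimetric inequality, which we apply to
the fixed point sets of branch cycles.
\begin{Proposition}\label{P:iso}
  Let the finite group $G$ act on a connected graph, transitively on
  its vertex set $V$. For $P\subseteq V$ and $u,v\in V$ set
\[
\delta_P(u,v)=\frac{\abs V}{\abs G}\cdot
\abs{\{\pi\in G\mid u^\pi\in P,\ v^\pi\notin P\}}.
\]
  Suppose that $\delta_P(u,v)\le\kappa$ for all adjacent $u,v$, and
  that for some integer $r\ge1$ the balls of radius $r$ have at least
  $24r\kappa$ vertices. Then $P$ or $V\setminus P$ has at most
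  $4r\kappa$ elements.
\end{Proposition}
This is a variant of the averaging arguments of Babai and Szegedy
\cite{BS} and of Coulhon and Saloff-Coste \cite{CSC}. It will force $A$
to ramify almost like a Galois cover. The idea that a small genus has
this effect appears, for the full curve of ordered pairs in a fiber, in
the work of Neftin and Zieve \cite{NZ}, who attribute it to Do and
Zieve. Proposition \ref{P:iso} makes it available for an arbitrary
component.

\paragraph{Convention.} Most proofs start from a sequence of
counterexamples. The word ``bounded'' and the symbols $O$, $o$, $\to$
refer to that sequence, and we pass to subsequences freely.

\section{Proof of Proposition \ref{P:iso} and two related lemmas}
Write $\beta(r)$ for the number of vertices in a ball of radius $r$.
For random $\pi\in G$, both $u^\pi$ and $v^\pi$ are uniformly
distributed. Hence
$\delta_P(u,v)=\delta_P(v,u)=\delta_{V\setminus P}(u,v)$, and we may
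assume $0<\abs P\le\abs V/2$. Clearly $\delta_P$ satisfies the triangle
inequality. If $W\subseteq V$, then at least $\abs W-\abs P$ elements
of $W^\pi$ lie outside $P$. Therefore
\begin{equation}\label{e:avg}
\sum_{v\in W}\delta_P(u,v)\ge\abs P\,(\abs W-\abs P).
\end{equation}
Set $j=\lfloor2\abs P/\beta(r)\rfloor$. The ball of radius $(3j+1)r$
about $u$ is all of $V$, or it contains $j+1$ disjoint balls of radius
$r$, centered on a geodesic at distances $0,3r,\dots,3jr$ from $u$. In
both cases it contains a set $W$ of size $2\abs P$. By \eqref{e:avg}
there is $v\in W$ with
\[
\frac{\abs P}2\le\delta_P(u,v)\le(3j+1)r\kappa
\le r\kappa+\frac{6r\kappa\abs P}{\beta(r)}\le r\kappa+\frac{\abs P}4 .
\]
This proves the proposition.

\begin{Lemma}\label{L:metric}
  Let the finite group $G$ act on a set $V$, preserving a pseudometric
  $\dist$. Suppose that each of $\sigma_1,\dots,\sigma_r\in G$ moves at
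  most $s$ points, and moves no point by more than $D$. Then the orbits
  of the normal subgroup generated by the $\sigma_i$ have diameter at
  most $rs^2D$.
\end{Lemma}
\begin{proof}
  Let $\Lambda$ consist of $0$ and of the distances between points moved
  by the same $\sigma_i$. So $\abs\Lambda\le rs^2+1$. Let $\sigma$ be
  conjugate to some $\sigma_i$. If $\dist(u,v^\sigma)\ne\dist(u,v)$,
  then $\sigma$ moves $u$, $v$ and $v^\sigma$, hence
  $\dist(u,v^\sigma)\in\Lambda$. Now walk through the orbit of $u$ by
  applying such elements $\sigma$. The distance from $u$ stays in
  $\Lambda$ and grows by at most $D$ in each step, so it never exceeds
  $(\abs\Lambda-1)D$.
\end{proof}

The next lemma covers the graphs to which Proposition \ref{P:iso} does
not apply. Compare the ring-like graphs of DeVos and Mohar \cite{DM}.
\begin{Lemma}\label{L:ring}
  Consider a sequence of finite connected vertex-transitive graphs with
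  $\abs V\to\infty$. Suppose there is $c$ such that for each $r\ge1$
  almost all members satisfy $\beta(r)\le cr$. Then, along a
  subsequence, $V$ has a partition into blocks of bounded size which
  can be arranged in a cycle, such that all automorphisms preserve the
  partition and the cycle.
\end{Lemma}
\begin{proof}
  We may assume that for each $r$ the rooted balls of radius $r$ are
  eventually isomorphic. By K\H onig's lemma they are the balls of an
  infinite, connected, locally finite, vertex-transitive graph
  $V_\infty$, which has linear growth. Trofimov \cite{Trofimov} proved
  that the automorphism group of such a graph of polynomial growth
  preserves a partition into finite blocks, and induces on the blocks a
  finitely generated virtually nilpotent group with finite stabilizers.
  In our case this group has linear growth. So it is virtually $\ZZ$,
  and modulo a finite normal subgroup it is infinite cyclic or infinite
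  dihedral. After merging blocks, we can therefore number them by $\ZZ$
  such that all automorphisms act by maps $i\mapsto\pm i+k$. Let
  $\varepsilon(u,v)$ be the absolute difference of the block numbers of
  $u$ and $v$. Pick $r$ such that $\varepsilon(u,v)\le1$ implies that
  $u$ and $v$ have distance at most $r$.

  Again by K\H onig's lemma, there is $R$ such that each isomorphism
  between rooted $R$-balls of $V_\infty$ agrees on the $r$-ball with an
  automorphism. Let $u,v$ be vertices at distance $\le r$ in a late
  member $V$ of the sequence. Define $\varepsilon(u,v)$ by identifying
  the $R$-ball about $u$ with one in $V_\infty$. This is independent of
  the identification, hence invariant under automorphisms of $V$.
  Moreover, an identification of much larger balls preserves
  $\varepsilon$ away from their boundary. So $\varepsilon=0$ is an
  equivalence relation on $V$ with classes of bounded size, and
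  $\varepsilon=1$ joins each class to exactly two others. For the same
  reason, the classes of adjacent vertices lie in one component of this
  $2$-regular graph. Thus it is a single cycle.
\end{proof}

\section{Almost Galois covers}
Let $L/\CC(t)$ be a finite Galois extension with group $G$. For
$\tau\in\hat\CC$ let $\sigma_\tau$ generate an inertia group above
$\tau$. A transitive $G$-set $V$ defines a cover $C_V\to\hat\CC$ of
degree $\abs V$. Its points above $\tau$ correspond to the cycles of
$\sigma_\tau$ on $V$, and the ramification indices are the cycle
lengths. Let $\ell_\tau(u)$ be the length of the cycle through $u$.

Let $u\in V$, let $v$ be an element of any $G$-set, and let $\Omega$ be
the orbit of $(u,v)$. The total ramification of $C_\Omega\to C_V$ is
\begin{equation}\label{e:ram}
\sum_\tau\ \sum_{(u',v')\in\Omega}\Bigl(\frac1{\ell_\tau(u')}-
\frac1{\lcm(\ell_\tau(u'),\ell_\tau(v'))}\Bigr).
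\end{equation}
A summand is at least $1/(2\ell_\tau(u'))$ if
$\ell_\tau(v')\nmid\ell_\tau(u')$, and vanishes otherwise. It is the
proportion of elements of $\gen{\sigma_\tau}$ which fix $u'$ and move
$v'$. Let $\rho_\tau(u,v)$ be the inner sum divided by $\abs\Omega$, and
set $\rho=\sum_\tau\rho_\tau$. So $\rho_\tau(u,v)$ is the probability
that a random element of a random conjugate of $\gen{\sigma_\tau}$ fixes
$u$ and moves $v$. In particular $\rho$ satisfies the triangle
inequality. If $u,v\in V$ and $P$ is the fixed point set of
$\sigma_\tau^k$, then
\begin{equation}\label{e:delta}
\delta_P(u,v)\le2k\abs V\rho_\tau(u,v).
\end{equation}

Recall that a Galois cover of $\hat\CC$ with ramification indices
$e_\tau$ has genus $\le1$ if and only if $\sum(1-1/e_\tau)\le2$, and
that otherwise this sum is at least $2+\frac1{42}$. We call a cycle of
$\sigma_\tau$ \emph{short} if its length is less than the order of
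$\sigma_\tau$.
\begin{Lemma}\label{L:flat}
  Suppose that $C_V$ has genus $0$.
  \begin{itemize}
  \item[(a)] If $L$ has genus $\le1$ and $G$ is faithful on $V$, then
    the short cycles of each $\sigma_\tau$ contain at most $12$ points.
  \item[(b)] Suppose that the short cycles of each $\sigma_\tau$ contain
    at most $s$ points. If $s=1<\abs V$, or if $s=12$ and $\abs V>1000$,
    then $L$ has genus $\le1$.
  \end{itemize}
\end{Lemma}
\begin{proof}
  Let $e_\tau$ be the order of $\sigma_\tau$. (a) Short cycles are branch
  points of the Galois cover of $C_V$ given by $L$, so there are at most
  four. If $e_\tau\le6$, each has length $\le3$. If $e_\tau>6$, then the
  ramification indices of $L/\CC(t)$ are $(e_\tau,e_\tau)$ or
  $(2,2,e_\tau)$, and $G$ is cyclic or dihedral. All subgroups of
  $\gen{\sigma_\tau}$ are then normal, so there is no short cycle.

  (b) The Riemann--Hurwitz formula gives
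  $2\abs V-2\ge(\abs V-s)\sum(1-1/e_\tau)$.
\end{proof}

A \emph{signature} is a map $e:\hat\CC\to\{1,2,\dots,\infty\}$ with
$\sum(1-1/e(\tau))=2$. Its values $>1$ form one of the tuples
\[
(2,2,2,2),\ (3,3,3),\ (2,4,4),\ (2,3,6),\ (2,2,\infty),\ (\infty,\infty).
\]
Let $p$ be a point of a cover $C\to\hat\CC$ which lies above $\tau$ and
has ramification index $e_p$. We call $p$ a \emph{cusp} if
$e(\tau)=\infty$. Any other point is \emph{regular} if $e_p=e(\tau)$,
\emph{irregular} if $e_p\ne e(\tau)$, and \emph{bad} if
$e_p\nmid e(\tau)$. Let $g(C)$ be the genus and $k(C)$ the number of
cusps. The Riemann--Hurwitz formula becomes
\begin{equation}\label{e:RH}
2g(C)-2+k(C)=\sum_{p\text{ irregular}}\Bigl(\frac{e_p}{e(\tau)}-1\Bigr).
\end{equation}
If a cover has no bad points, then neither has its Galois closure. So a
rational function without bad points is flat.

A sequence of covers of bounded genus, each with a signature, is
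\emph{almost Galois} if the sum of $e_p$ over the irregular points is
bounded. Then $k(C)$ is bounded too, by \eqref{e:RH}.
\begin{Proposition}\label{P:AG}
  Let $A$ run through a sequence of rational functions of degrees
  $N\to\infty$. Suppose that the set $V$ of solutions of $A(x)=t$ carries
  a connected $G$-invariant graph such that
  \begin{itemize}
  \item[(i)] $N\rho(u,v)\le\kappa$ for all adjacent $u,v$, with a
    constant $\kappa$, and
  \item[(ii)] for each $c$ there is $r\ge1$ such that almost all members
    satisfy $\beta(r)\ge cr$.
  \end{itemize}
  Then a subsequence is almost Galois for suitable signatures.
\end{Proposition}
\begin{proof}
  By \eqref{e:delta} and Proposition \ref{P:iso}, for each $k$ there is
  an integer $c_k\ge1$ such that, for almost all members and all $\tau$,
  the element $\sigma_\tau^k$ fixes at most $c_k$ points or moves at most
  $c_k$ points.

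  First consider those $\tau$ for which the set $P_\tau$ of points moved
  by $\sigma_\tau$ has size $\le c_1$, and set $e(\tau)=1$ for them. Pick
  $u\in V$ and a set $W$ of $2c_1$ vertices within distance $2c_1$ from
  $u$. By \eqref{e:avg} and \eqref{e:delta},
\[
c_1\sum_\tau\abs{P_\tau}\le\sum_{v\in W}2N\rho(u,v)\le8c_1^2\kappa .
\]
  So $\sum\abs{P_\tau}$ is bounded.

  Each remaining $\tau$ contributes at least $(N-c_1)/2$ to the total
  ramification $2N-2$ of $A$, so there are at most four of them. Number
  them. By a diagonal argument we may assume that for each of them and
  each $k$, eventually the same one of the two alternatives holds. Let
  $e(\tau)$ be the least $k$ for which $\sigma_\tau^k$ moves at most
  $c_k$ points, and $e(\tau)=\infty$ if there is no such $k$. In the
  first case all but boundedly many points lie in cycles of length
  $e(\tau)$. In the second case $\sigma_\tau$ has $o(N)$ cycles. Dividing
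  the Riemann--Hurwitz formula by $N$ shows that $e$ is a signature.
\end{proof}

For a cover $C$ with a signature set
\[
s(C)=\sum_{p\text{ irregular}}\frac{e_p-\gcd(e_p,e(\tau))}{e(\tau)} .
\]
If $C$ has a bad point, then $s(C)\ge\frac16$.
\begin{Lemma}\label{L:genus}
  Let $C_1$ and $C_2$ be almost Galois for the same signatures. Let $Z$
  be a component of their normalized fiber product, of degree $m$ over
  $C_1$ and $n$ over $C_2$. Then
\[
2g(Z)-2+k(Z)=s(C_1)\,m+s(C_2)\,n+O(1).
\]
\end{Lemma}
\begin{proof}
  Apply \eqref{e:RH} to $Z$. A point above two regular points is
  regular. The points above two irregular points are bounded in number
  and in index. Now let $p\in C_1$ be irregular, and set $e=e(\tau)$,
  $c=\gcd(e_p,e)$. A point above $p$ and a regular point of $C_2$ has
  index $e/c$ over $p$. So there are $mc/e+O(1)$ such points, and each
  contributes $e_p/c-1$. The same holds with $C_1$ and $C_2$ exchanged.
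\end{proof}

\section{The polynomials $z^a(1-z)^b$}
We begin with some known properties of these polynomials.
\begin{Lemma}\label{L:F}
  Set $n=a+b$.
  \begin{itemize}
  \item[(a)] If $\gamma_1,\dots,\gamma_k\in\CC^*$ are distinct, then
    $\prod_i(F(x)-\gamma_it)$ has Galois group $S_n^k$ over $\CC(t)$.
    For each $i$, some $\sigma_\tau$ is a transposition in the $i$-th
    factor.
  \item[(b)] Let $x\ne y$ be non-constant functions with
    $F(x)=\gamma F(y)$. Then $x=X_\gamma(z)$ and $y=Y_\gamma(z)$ for some
    $z\in\CC(x,y)$.
  \end{itemize}
\end{Lemma}
\begin{proof}
  (a) Outside the fibers of $0$ and $\infty$, the polynomial $F$ has just
  one critical point, which is simple. So its monodromy group is
  generated by $(1,2,\dots,n)$ and the transposition $(1,a+1)$. As
  $\gcd(a,n)=1$, this group is $S_n$. The transpositions of the $k$
  factors occur at distinct points $\tau$.

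  (b) The functions $U=x/(\alpha y)$ and $W=(1-y)/(1-x)$ satisfy
  $U^a=W^b$. So $U=z^b$ and $W=z^a$ for a product $z$ of powers of $U$ and
  $W$. This gives $y(1-\alpha z^{n})=1-z^a$. If $z$ were constant, then
  $z^a=\alpha z^b=1$ and $x=y$.
\end{proof}
In particular, $X_\gamma$ and $Y_\gamma$ have the natural monodromy group
$S_n$ if $\gamma\ne1$, and $S_{n-1}$ if $\gamma=1$. So they are
indecomposable for $n\ge3$.

The goal of this section is
\begin{Proposition}\label{P:toric}
  Let $A$ and $B$ be sequences of rational functions which are almost
  Galois for the same signatures, and which both have bad points. Let
  $A(x)=B(y)=t$, where $\CC(x,y)$ has bounded genus. Suppose that
  $m=[\CC(x,y):\CC(x)]$ and $n=[\CC(x,y):\CC(y)]$ tend to infinity, with
  $m/n$ and $n/m$ bounded. Then, along a subsequence and after linear
  fractional changes of $x$, $y$ and $t$,
\[
F(x)=\gamma F(y),\qquad t=w\ \text{ or }\ t=w+1/w,\qquad
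\text{where }w=cF(x)^\nu,
\]
  for some $F$, some $c,\gamma\in\CC^*$ and some $\nu\ge1$.
\end{Proposition}
The proof leads to the following problem about partitions.
\begin{Lemma}\label{L:gcd}
  Let $M,N\to\infty$, with $M/N$ and $N/M$ bounded. For
  $\tau\in\{0,\infty\}$ let $(a_i)$ be a partition of $M$ into $p_\tau$
  parts and $(b_j)$ a partition of $N$ into $q_\tau$ parts, and set
\[
D_\tau=(p_\tau-1)N+(q_\tau-1)M-\sum_{i,j}\gcd(a_i,b_j).
\]
  Suppose that $p_0+p_\infty$ and $q_0+q_\infty$ are bounded and at least
  $3$, that the parts of the four partitions have greatest common divisor
  $1$, and that $D_0+D_\infty\le o(N)$. Then $M=N$ along a subsequence.
  Moreover, for one $\tau$ both partitions have a single part, and for
  the other they are the same partition into two parts.
\end{Lemma}
\begin{proof}
  Call a number \emph{large} if its ratio to $N$ is bounded away from
  $0$, and \emph{small} if it is $o(N)$. We may assume that each greatest
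  common divisor below is large or small. If two large numbers divide a
  common number of size $O(N)$, then their greatest common divisor is
  large. Let $h_\tau$ be the greatest common divisor of all parts at
  $\tau$. Dropping the index $\tau$, we claim:
  \begin{itemize}
  \item[($*$)] $D\ge-h$. If $h$ is small and $D\le o(N)$, then $p=1$ or
    $q=1$; in this situation $p<q$ implies $M<N$, and $q<p$ implies
    $N<M$.
  \end{itemize}
  If $p,q\ge2$, then
  $D\ge\sum_{i,j}\bigl(\frac{a_i+b_j}2-\gcd(a_i,b_j)\bigr)\ge0$. If in
  addition $D=o(N)$, then each $\gcd(a_i,b_j)$ differs from $a_i$ and
  from $b_j$ by $o(N)$. So all these numbers are large, and so is $h$.
  Now let $p=1$, and set $c_j=M/\gcd(M,b_j)$. Then
\[
D=M\Bigl(\sum_j\bigl(1-\tfrac1{c_j}\bigr)-1\Bigr),\qquad
h=\frac M{\lcm(c_1,\dots,c_q)} .
\]
  If two of the $c_j$ exceed $1$, then $D\ge0$, and otherwise $D=-h$. If
  $h$ is small, then some $c_j\to\infty$, and $D\le o(N)$ forces all
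  others to be $1$. For $q\ge2$ this means that $M$ divides some $b_j<N$.
  The case $q=1$ is symmetric, and ($*$) is proved.

  As $h_0$ and $h_\infty$ are coprime divisors of $M$, we may assume that
  $h_0$ is small. If $h_\infty$ were small too, then $D_\tau\le o(N)$ for
  both $\tau$. By ($*$) we would have $q=1<p$ for one $\tau$ and $p=1<q$
  for the other, hence $N<M<N$. So $h_\infty$ is a large divisor of $M$
  and $N$, and
\begin{equation}\label{e:D0}
D_0\le h_\infty+o(N).
\end{equation}
  From now on $a_i,b_j,p,q$ refer to $\tau=0$.

  Suppose that $\gcd(b_1,\dots,b_q)$ is large. Then some large number
  divides $M$, all $b_j$, and all those $a_i$ which have a large common
  divisor with some $b_j$. Since $h_0$ is small, this number fails to
  divide one of the $a_i$, and hence two of them, as it divides their
  sum. Therefore $\sum\gcd(a_i,b_j)\le(p-2)N+o(N)$, that is
  $D_0\ge N+(q-1)M-o(N)$. Now \eqref{e:D0} gives $q=1$ and $h_\infty=N$.
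  But then $q_0+q_\infty=2$, a contradiction. So $\gcd(b_1,\dots,b_q)$ is
  small, and likewise $\gcd(a_1,\dots,a_p)$. In particular $p,q\ge2$.

  Join $a_i$ and $b_j$ if $\gcd(a_i,b_j)$ is large. The parts in a
  connected component with at least one edge have a large common divisor,
  so this component misses some $a_i$ and some $b_j$. Thus, whether or
  not there are edges, we can split the parts into two classes with no
  edge between them, each containing some $a_i$ and some $b_j$. It
  follows that $\sum_i\gcd(a_i,b_j)\le(p-1)b_j+o(N)$ for each $j$, so
  $D_0\ge(q-1)M-o(N)$. Likewise $D_0\ge(p-1)N-o(N)$. By \eqref{e:D0} we
  get $p=q=2$ and $h_\infty=M=N$, hence $p_\infty=q_\infty=1$. Number the
  parts by their classes. Then \eqref{e:D0} says
\[
\gcd(a_1,b_1)+\gcd(a_2,b_2)\ge N-o(N).
\]
  So $\gcd(a_i,b_i)$ differs from $a_i$ and from $b_i$ by $o(N)$. For an
  index with $a_i\ge N/2$ this forces $a_i=b_i$, and the lemma follows.
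\end{proof}

\begin{proof}[Proof of Proposition \ref{P:toric}]
  By Lemma \ref{L:genus} the curve with function field $\CC(x,y)$ has
  cusps. If the signature is $(\infty,\infty)$, place it at $0,\infty$
  and set $w=t$. If it is $(2,2,\infty)$, place it at $2,-2,\infty$ and
  let $w+1/w=t$. Let $C_1$, $C_2$, $Z$ be the curves with function fields
  $\CC(x,w)$, $\CC(y,w)$, $\CC(x,y,w)$. We view them as covers of the
  $w$-sphere, with signature $(\infty,\infty)$ at $0,\infty$.

  Adjoining $w$ to $\CC(x)$ or $\CC(y)$ ramifies only at irregular points,
  and adjoining it to $\CC(x,y)$ ramifies only at points above two
  irregular points. So the three genera are bounded. If $p$ is not a cusp
  of $A$ or $B$, then a point of $C_i$ above $p$ has index
  $e_p/\gcd(e_p,e(\tau))$ over the $w$-sphere. Hence $C_1$ and $C_2$ are
  almost Galois, and $s_i=s(C_i)\ge1$. The degrees of $Z$ over $C_1$ and
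  $C_2$ differ from $m$ and $n$ by factors of at most $2$, and we call
  them $m$ and $n$ again. Lemma \ref{L:genus} gives
\begin{equation}\label{e:cusps}
k(Z)=s_1m+s_2n+O(1).
\end{equation}
  As $k(Z)\le k(C_1)m$, we get $s_1<k(C_1)$. But
  $2g(C_1)-2+k(C_1)=s_1$ by \eqref{e:RH}. So $C_1$ is a sphere with
  $k(C_1)=s_1+2\ge3$, and similarly for $C_2$.

  Let $\nu$ be the greatest common divisor of the orders of the zeros and
  poles of $w$ on $C_1$ and $C_2$. Then $w=w_0^\nu$, where $w_0$ lies in
  both function fields. Let $M$ and $N$ be its degrees on $C_1$ and $C_2$.
  Outside its zeros and poles, $w_0$ has total ramification $s_i$ on
  $C_i$.

  Let $G$ be the group of the Galois closure of $Z$ over the
  $w_0$-sphere, and let $V_1,V_2$ be the $G$-sets of $C_1,C_2$. Then $Z$
  belongs to an orbit in $V_1\times V_2$, which we view as a bipartite
  graph. Its density is $\eta=m/N=n/M$. We claim that $\eta\to1$.

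  Let $K$ be the normal subgroup generated by the $\sigma_\tau$ with
  $\tau\ne0,\infty$. Its fixed field is generated by a root of $w_0$, so
  $G/K$ is cyclic. If $K$ has $j_i$ orbits on $V_i$, then $w_0$ is a
  $j_i$-th power on $C_i$. Thus $\gcd(j_1,j_2)=1$, and $G$ is transitive
  on the pairs consisting of a $K$-orbit in $V_1$ and one in $V_2$. So
  each $v\in V_2$ is adjacent to the proportion $\eta$ of each $K$-orbit
  in $V_1$. For $u,u'\in V_1$ let $\dist(u,u')$ be the number of neighbors
  of $u$ which are not neighbors of $u'$. This is an invariant
  pseudometric, and its average over the pairs in a $K$-orbit is
\[
N\eta(1-\eta)=m(1-\eta).
\]
  On the other hand, only boundedly many $\sigma_\tau$ with
  $\tau\ne0,\infty$ are nontrivial. Each moves boundedly many points of
  $V_1\cup V_2$, and hence moves each $u\in V_1$ by a bounded distance. By
  Lemma \ref{L:metric} the average is bounded, which proves the claim.

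  Above two points where $w_0$ has multiplicities $a_i$ and $b_j$ there
  are at most $\gcd(a_i,b_j)$ points of $Z$. So \eqref{e:cusps} and
  $\eta\to1$ show that Lemma \ref{L:gcd} applies to the zeros and poles of
  $w_0$. After possibly inverting $w$ and $w_0$, the function $w_0$ has on
  both curves a single pole and two zeros, of the same coprime orders $a$
  and $b$. If $w\notin\CC(x)$, then the cusps of $C_1$ come in pairs,
  contrary to $k(C_1)=3$. So $w\in\CC(x)$, and likewise $w\in\CC(y)$.
  After linear fractional changes, $w_0$ is a constant multiple of both
  $F(x)$ and $F(y)$.
\end{proof}

\section{Proof of Theorem \ref{T:min}}\label{S:min}
Consider a minimal solution of \eqref{e:main}. Set $x=X(z)$, $y=Y(z)$,
$t=A(x)$, and
\[
m=\deg X,\qquad n=\deg Y,\qquad N=\deg A.
\]
Let $G$ be the group of the Galois closure of $\CC(z)/\CC(t)$, and let
$V_1,V_2$ be the sets of conjugates of $x,y$. The orbit of $(x,y)$ is a
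bipartite graph with $Nm$ edges, in which the vertices of $V_1$ have
valency $m$ and those of $V_2$ have valency $n$. It is connected, because
$\CC(x)\cap\CC(y)=\CC(t)$ means that the stabilizers of $x$ and $y$
generate $G$.

Call two distinct elements of $V_1$ adjacent if they have a common
neighbor in $V_2$. This makes $V_1$ a connected graph with
$\beta(1)\ge n$. As $X$ and $Y$ have total ramification $2m-2$ and
$2n-2$, the triangle inequality gives
\begin{equation}\label{e:kappa}
N\rho(u,u')\le2+2n/m\qquad\text{for adjacent }u,u'\in V_1.
\end{equation}

Suppose that $A$ is flat and $n>1000$. Let $L_1$ be the Galois closure of
$\CC(x)/\CC(t)$. The group of $L_1(y)/\CC(y)$ embeds into that of
$L_1/\CC(t)$, and inertia groups are mapped into inertia groups. It is
transitive on the $n$ neighbors of $y$, and this action belongs to the
cover $Y$. By both parts of Lemma \ref{L:flat}, $L_1(y)$ has genus
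$\le1$. So the solution is equivariant, with $S$ and $S'$ the curves of
$L_1$ and $L_1(y)$. The same argument applies if $B$ is flat.

Now take a sequence of counterexamples with $m\ge n\to\infty$. Neither
$A$ nor $B$ is flat. By Proposition \ref{P:AG} we may assume that $A$ is
almost Galois for signatures $e$. We show that the same holds for $B$.

Let $I$ be the number of pairs $(\tau,v)$ with $v\in V_2$ and
$\ell_\tau(v)\ne e(\tau)<\infty$. This is the sum of the indices of the
irregular points of $B$. For such a pair, $v$ has $n-O(1)$ neighbors $u$
with $\ell_\tau(u)=e(\tau)$. By \eqref{e:ram}, each of these edges
contributes at least $1/12$ to the ramification of $X$ or of $Y$. Hence
$I=O(m/n)=o(m)$.

As $A$ has a bad point, there are $\tau$ and $u\in V_1$ with
$\ell_\tau(u)\nmid e(\tau)<\infty$. At least $m-I$ neighbors $v$ of $u$
satisfy $\ell_\tau(v)=e(\tau)$, and each of these edges contributes at
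least $1/12$ to the ramification of $Y$. So $m-I\le24n$. Therefore
$m=O(n)$ and $I=O(1)$.

Thus $B$ is almost Galois for $e$, and Proposition \ref{P:toric} applies.
We have $F(x)\in\CC(x)\cap\CC(y)=\CC(t)$, so $t=w$ and $\nu=1$. Lemma
\ref{L:F}(b) finishes the proof of Theorem \ref{T:min}.

\medskip
For Theorem \ref{T:Ritt} we also need the case where $\deg Y$ is bounded.
\begin{Proposition}\label{P:bounded}
  For each $n$ there is a constant $c$ such that in every minimal solution
  with $\deg Y=n$, either $A$ is equivalent to a power $F(z)^\nu$, or
  $A=A_0\circ A_1$ with $A_0$ flat and $\deg A_1\le c$.
\end{Proposition}
\begin{proof}
  Take a sequence of counterexamples with $c\to\infty$. Functions of
  degree $1$ are flat, so $N\to\infty$. We use the graph on $V_1$, and
  replace $G$ with the group which it induces there. We may assume that
  each $\beta(r)$ is eventually constant or tends to infinity.

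  If condition (ii) of Proposition \ref{P:AG} fails, then Lemma
  \ref{L:ring} applies. Its blocks give a decomposition $A=A_0\circ A_1$
  with $\deg A_1$ bounded, where the monodromy group of $A_0$ consists of
  rotations and reflections of a long cycle. So $A_0$ is flat by Lemma
  \ref{L:flat}(b), a contradiction. Hence (ii) holds, and by
  \eqref{e:kappa} we may assume that $A$ is almost Galois.

  Suppose that $\beta(1)$ is bounded. Let $K$ be the normal subgroup
  generated by the elements $\sigma_\tau^{e(\tau)}$ with $e(\tau)<\infty$.
  Boundedly many of them are nontrivial, and each moves a bounded number
  $s$ of vertices. Every vertex is within distance $s$ from a fixed one,
  so it is moved by at most $2s$. By Lemma \ref{L:metric} the $K$-orbits
  have bounded diameter, hence bounded size. They give $A=A_0\circ A_1$
  with $\deg A_1$ bounded, where $A_0$ has no bad points. This is again a
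  contradiction.

  So $\beta(1)\to\infty$. If $u,u'$ are adjacent, then $\CC(u,u')$ lies in
  a conjugate of the Galois closure of $\CC(z)/\CC(y)$, and so it has
  bounded genus. The adjacent pairs form at most $n^2$ orbits, hence
  $[\CC(u,u'):\CC(u)]\to\infty$ for one of them. As $A$ is not flat,
  Proposition \ref{P:toric} applies to $A(u)=A(u')$. After linear
  fractional changes we get $t=w$ or $t=w+1/w$, where $w=c'F(u)^\nu$ and
  $\deg F\to\infty$. The first case is excluded by assumption.

  In the second case each $v\in V_1$ satisfies $c'F(v)^\nu=w^{\pm1}$, and
  both signs occur. As the graph is connected, there are adjacent $v,v'$
  such that $F(v)F(v')$ is a constant $\gamma$. Consider the covers $F$ and
  $\gamma/F$, with signature $(\infty,\infty)$. The pole of $F$ has order
  $a+b$, which is prime to the orders $a,b$ of the poles of $\gamma/F$, and
  similarly for the zeros. So $\CC(v,v')$ has degree $a+b$ over $\CC(v)$
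  and over $\CC(v')$, and it has at most four cusps. By Lemma
  \ref{L:genus} its genus is unbounded, the final contradiction.
\end{proof}

\section{Proof of Theorem \ref{T:Ritt}}
Let $G$ be the group of the Galois closure of $\CC(z)/\CC(t)$, where
$t=h(z)$, and let $H$ be the stabilizer of $z$. So $H$ is core-free, that
is, it contains no nontrivial normal subgroup of $G$. The complete
decompositions of $h$ correspond to the maximal chains in the set of
groups $U$ with $H<U<G$. Split this set into \emph{components}, the
classes of the equivalence relation generated by inclusion.

We use induction on $\deg h$. Two maximal chains with a common member are
connected by the substitutions of the theorem, by induction applied above
and below that member. Hence so are any two maximal chains in the same
component. If $\deg h\le d$ we use (a). So it suffices to show that for
$\deg h$ sufficiently large, the identities (b)--(f) link all components.
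Suppose that this fails for a sequence with $\deg h\to\infty$.

If $U$ and $W$ lie in different components, then $U\cap W=H$ and
$\gen{U,W}=G$, so they define a minimal solution of \eqref{e:main}. Let
$M_1$ and $M_2$ be maximal subgroups of $G$ in two components which are not
linked, and let $h=A\circ X=B\circ Y$ be the corresponding solution. Here
$A$ and $B$ are indecomposable. We use the notation of Section
\ref{S:min}.

\begin{Lemma}
  $h$ is not flat.
\end{Lemma}
\begin{proof}
  Suppose otherwise. Then all minimal solutions with composite $h$ are
  equivariant. Since $\abs G>60$, the group $G$ has an abelian normal
  subgroup $T$ with at most two generators, such that $G/T$ is cyclic of
  order $1,2,3,4$ or $6$. If the Galois closure has genus $0$, we can take
  $T$ cyclic of index $\le2$.

  Suppose that $HT=G$. Then $H\cap T$ is normal, hence trivial, and
  $U\mapsto U\cap T$ identifies the groups between $H$ and $G$ with the
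  $H$-submodules of $T$. So $T$ is the direct sum of the maximal submodules
  $M_1\cap T$ and $M_2\cap T$, which are therefore simple. Thus $X$ and $Y$
  are indecomposable, $\deg X=\deg B$, and we have an identity (b).

  So $H<HT<G$. Let $M$ be a maximal subgroup of $G$ in a component which
  does not contain $HT$. Then $MT=G$, and $M\cap T=H\cap T$ is normal,
  hence trivial. So $M\cong G/T$, and $T$ is a simple $M$-module, of order
  $p$ or $p^2$ for a prime $p$. In genus $1$ we have $H\ne1$. So in both
  genera $q=[M:H]$ is $2$ or $3$, and the chain through $M$ has degrees
  $(\abs T,q)$. A maximal chain through $HT$ has degrees $(q,\abs T)$ or
  $(q,p,p)$, the latter only in genus $1$. Thus (b) or (f) links every
  component to that of $HT$, a contradiction.
\end{proof}
Consequently, the left factor of $h$ which belongs to a core-free group is
not flat, and its degree tends to infinity. We also note:
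\begin{equation}\label{e:core}
\text{If $U$ is in the component of $M_1$ and not core-free, then }G=UM_2.
\end{equation}
Indeed, the core $K$ of $U$ does not lie in $U\cap M_2=H$, so $KM_2=G$.

\begin{Lemma}
  $M_1$ and $M_2$ are not both core-free.
\end{Lemma}
\begin{proof}
  Otherwise $A$ and $B$ are not flat and have unbounded degrees. If
  $\deg X$ and $\deg Y$ tend to infinity, then Theorem \ref{T:min} yields
  (c). So assume that $j=\deg Y$ is constant. As $A$ is indecomposable, it
  is equivalent to $F$ by Proposition \ref{P:bounded}. So $G=S_N$ acts
  naturally on $V_1$. The maximal subgroup $M_2$ preserves the set of the
  $j$ neighbors of $y$, hence it is the stabilizer of this set. So $V_2$
  is the set of $j$-subsets of $V_1$. Some $\sigma_\tau$ is a
  transposition, and each $j$-subset which contains its two moved points
  gives a branch point of $Y$. Thus $\binom{N-2}{j-2}\le2j-2$, which forces
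  $j=2$. Now $\CC(z)$ is generated by two elements of $V_1$, and $M_2$
  exchanges them. This is (d).
\end{proof}
So we may assume that $M_1$ has a core $K\ne1$. Then $G=KM_2$, the
bipartite graph is complete, and
\[
\deg X=\deg B,\qquad\deg Y=\deg A.
\]
Furthermore, $M_2$ induces on $V_1$ the same group as $G$. So $Y$ has the
same monodromy group as $A$, and is indecomposable.

\begin{Lemma}
  $X$ is decomposable.
\end{Lemma}
\begin{proof}
  Suppose otherwise. If $\deg A$ and $\deg B$ tend to infinity, then
  Theorem \ref{T:min} yields (b) or (c). So one of them is bounded. Its
  group is not core-free, and we may assume that it is $\deg A$.

  We argue as in \cite{PakZero}. Let $e_\tau$ be the order of $\sigma_\tau$
  on $V_1$. Since the bipartite graph is complete, a point of
  $B^{-1}(\tau)$ whose index is not divisible by $e_\tau$ is a branch point
  of $Y$. So $\abs{B^{-1}(\tau)}\le\deg B/e_\tau+O(1)$. As
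  $\deg B\to\infty$, the Riemann--Hurwitz formula for $B$ gives
  $\sum(1-1/e_\tau)\le2$. Hence $A$ is flat.

  If its monodromy group $Q$ is $S_4$ or $A_5$, then the solution is
  equivariant. Otherwise the primitive group $Q$ has an abelian normal
  subgroup with cyclic quotient. So $Q$ is regular, or it is an affine
  group whose point stabilizer is cyclic, faithful and irreducible. In both
  cases a nontrivial element fixes at most one point. Then $Y$ is flat by
  Lemma \ref{L:flat}(b), and again the solution is equivariant. So we have
  (b), a contradiction.
\end{proof}

We can now finish the proof. The group $M_2$ is core-free, for otherwise $X$
would be indecomposable for the same reason as $Y$. So $B$ is not flat, and
$\deg B\to\infty$. Moreover $B$ is not equivalent to $F$, because then $G$
and $M_1$ would be the symmetric and the alternating group on $V_2$, and $X$
would be indecomposable.

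Pick $U$ with $H<U<M_1$, and let $f\circ X'=B\circ Y$ be the minimal
solution which belongs to $U$ and $M_2$. From $[U:H]<[M_1:H]=[G:M_2]$ we get
$UM_2\ne G$. So $U$ is core-free by \eqref{e:core}, $f$ is not flat, and
$\deg f\to\infty$. Proposition \ref{P:bounded}, applied to $B$, shows that
$\deg X'\to\infty$. Then Theorem \ref{T:min} shows that $\deg Y$ is bounded.
So Proposition \ref{P:bounded} applies to $f$.

Suppose that $f=f_0\circ f_1$ with $f_0$ flat and $\deg f_1$ bounded. The
group $U_0\ge U$ of $f_0$ is not core-free. So \eqref{e:core} gives
$\deg f_0=[M_2:H]=\deg Y$, contrary to $\deg f\to\infty$.

Thus we may assume $f=F^\nu$, where $\nu\ge2$ because $f$ is decomposable.
Set $n=\deg F$, $x_1=X'(z)$ and $w=F(x_1)$, so $w^\nu=t$. The stabilizer
$U_0$ of $w$ is normal of index $\nu$, and $G=U_0M_2$ by \eqref{e:core}. So
$H=U_0\cap M_2$ is normal of index $\nu$ in $M_2$. The conjugates of $x_1$
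under $M_2$ are therefore elements $x_\zeta\in\CC(z)$ with
$F(x_\zeta)=\zeta w$, one for each $\nu$-th root of unity $\zeta$. Their
pointwise stabilizer $W$ satisfies $H\le W\le U$ and is normalized by $M_2$.
The group $WM_2$ is not $G$, so $W\le M_2$ and $W=H$. Hence the $x_\zeta$
generate $\CC(z)$.

By Lemma \ref{L:F}(a), applied over $\CC(w)$, we have $\deg X'=n^{\nu-1}$.
For each $\zeta\ne1$, the transposition in the factor of $\zeta$ contributes
$n^{\nu-1}$ to the ramification of $X'$. So
\[
(\nu-1)n^{\nu-1}\le2n^{\nu-1}-2,
\]
and $\nu=2$. Now $F(x_1)=-F(x_{-1})$, and $M_2$ exchanges $x_1$ and $x_{-1}$.
This is the identity (e), and it links the two components. This contradiction
proves Theorem \ref{T:Ritt}.

\section{Proof of Theorem \ref{T:real}}
Let $\bar g$ arise from $g$ by conjugating the coefficients. A field
$\CC(k)\subseteq\CC(z)$ with $\CC(k)=\CC(\bar k)$ is generated by a real
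rational function, see \cite[Lemma 4.1]{Mueller}. So $\CC(g,\bar g)=\CC(z)$,
and $\CC(g)\cap\CC(\bar g)=\CC(h)$ for some non-constant $h\in\RR(z)$. We
obtain a minimal solution
\[
h=A\circ g=\bar A\circ\bar g,
\]
to which Theorem \ref{T:min} applies. We take $d\ge1000$.

Suppose that it is equivalent to $F\circ X_\gamma=\gamma F\circ Y_\gamma$.
Then $A$ has exactly one value with a single preimage, and exactly one with
two preimages. These values are the same for $\bar A$, so they are real.
After a real change of $h$ and a complex change of $g$ we have $A=cF$, hence
$F(g)=(\bar c/c)F(\bar g)$. Now let $\gamma=\bar c/c$, so $\abs\alpha=1$. By
Lemma \ref{L:F}(b), $g=X_\gamma\circ\mu$ and $\bar g=Y_\gamma\circ\mu$ with
$\mu$ linear fractional. From $g/\bar g=\alpha\mu^b$ we see that $\abs\mu=1$
on $\hat\RR$. Finally \eqref{e:AZ} gives
\[
1-g=\frac{1-\alpha\mu^b}{1-\alpha\mu^{a+b}} .
\]
This is (b). At most one of the $a+b$ zeros of the denominator cancels, and
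all of them lie in $\hat\RR$. So $g$ is not injective on $\hat\RR$.

In the remaining case $A$ and $\bar A$ are flat. We first show that $h$ is
flat. Use the notation of Section \ref{S:min}, so $N\ge m=n>1000$. Let
$e_\tau$ and $e'_\tau$ be the orders of $\sigma_\tau$ on $V_1$ and $V_2$. By
Lemma \ref{L:flat}(a), at least $(N-24)m$ edges join cycles of these lengths.
If $e_\tau\ne e'_\tau$ and one of them is $\le6$, then each such edge
contributes at least $1/12$ to the ramification of $g$ or $\bar g$. This
gives $(N-24)m\le48m$, which is false. So $e_\tau=e_\tau'$ unless both exceed
$6$. The Galois closure of $h$ has the ramification indices
$\lcm(e_\tau,e'_\tau)$. Either these are the $e_\tau$, or they have the form
$(k,k')$ or $(2,2,k)$. So it has genus at most $1$.

If the genus were $0$, then $G$ would have a cyclic subgroup $T$ of index
$\le2$. The stabilizers of $x$ and $y$ have the same order, so one of their
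intersections with $T$ contains the other with index $\le2$. This gives the
contradiction $m\le4$.

So the Galois closure is a torus. The stabilizers of $z$, $g(z)$ and
$\bar g(z)$ lift to crystallographic groups $\Delta_0$, $\Delta_1$ and
$\Delta_2$, with $\Delta_0=\Delta_1\cap\Delta_2$. Their quotient maps are
$\theta_0$, $\theta_1=g\circ\theta_0$ and $\bar g\circ\theta_0$. As $h$ is
real, complex conjugation on the $z$-sphere lifts to the torus, and hence to
anticonformal isometries of $\CC$. These lifts form a coset of $\Delta_0$.
They normalize $\Delta_0$, and conjugation by them exchanges $\Delta_1$ and
$\Delta_2$. A point lies in $\theta_0^{-1}(\hat\RR)$ if and only if it is
fixed by a lift, which is then a reflection. So $\theta_0^{-1}(\hat\RR)$ is a
union of mirrors, finitely many modulo $\Delta_0$. This proves (a).

Now let $g$ be injective on $\hat\RR$. Let $\Gamma$ be one of the mirrors, $s$
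its reflection, and $\Lambda$ the translation lattice of $\Delta_1$. We claim
that all nontrivial rotations in $\Delta_1$ have order $2$, and that none has
its center on $\Gamma$.

Suppose otherwise. If $\pi\in\Delta_1$ is a rotation of order $\ge3$, set
$\Gamma'=\pi(\Gamma)$. If there is no such rotation, let $\pi\in\Delta_1$ be a
half-turn about a point of $\Gamma$. It commutes with $s$, so it lies in
$\Delta_0$, and we let $\Gamma'$ be the mirror of $s\pi$. In both cases
$\theta_1$ maps all $\Lambda$-translates of $\Gamma$ and $\Gamma'$ into the
Jordan curve $g(\hat\RR)$. So these lines can cross only where $\theta_1$ is
not locally injective, that is, at rotation centers of $\Delta_1$. There are
at most six of those modulo $\Lambda$.

Since $s$ normalizes the translation lattice of $\Delta_0$, there are
primitive vectors $\omega,\omega'\in\Lambda$ parallel to $\Gamma,\Gamma'$. The
images of the two lines in $\CC/\Lambda$ meet in
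$[\Lambda:\ZZ\omega+\ZZ\omega']$ points, so this index is at most $6$. The
linear part of $s$ fixes $\omega$. It maps $\omega'$ to $\pm\pi^{-1}\omega$ in
the first case, and to $-\omega'$ in the second. These vectors lie in
$\Lambda$, so the translations by $\omega$ and $\omega'$ lie in
$\Delta_1\cap\Delta_2=\Delta_0$. Therefore
$\deg g=[\Delta_1:\Delta_0]\le36$, and this contradiction proves the claim.

Put the origin at the center of a half-turn in $\Delta_0$. Then $\theta_0$ and
$\theta_1$ are linear fractional functions of the $\wp$-functions of two
nested lattices. The set $\theta_0(\Gamma)$ is compact, and it is open in
$\hat\RR$ because $\theta_0$ has no critical point on $\Gamma$. Hence
$\theta_0(\Gamma)=\hat\RR$ and $g(\hat\RR)=\theta_1(\Gamma)$.

\section{Some examples}
The three identities in Theorem \ref{T:Ritt} which change the degrees do occur
with indecomposable factors of arbitrarily large degree. The monodromy groups
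of the functions $B$ below appear in the classification in \cite{NZ}.
\begin{Example}
  With $\alpha=1$ we have $X_1(1/z)=Y_1(z)$, so $F\circ X_1=B\circ(z+1/z)$. The
  monodromy group of $B$ is $S_n$ acting on $2$-subsets, which is primitive
  for $n\ge5$. This gives (d).
\end{Example}
\begin{Example}
  The involution which exchanges $X_{-1}$ and $Y_{-1}$ changes the sign of
  $F\circ X_{-1}$, so $z^2\circ F\circ X_{-1}=B\circ J_{-1}$. By Lemma
  \ref{L:F}(a), the monodromy group of $B$ is $S_n\wr S_2$ in its product
  action, which is primitive for $n\ge3$. This gives (e). For $a=1$, $b=2$ the
  identity reads
\[
z^2\circ z(1-z)^2\circ\frac{z^2(z-1)}{z^3+1}
=\frac{z^4(z-2)}{(z-1)^6(z+2)^3}\circ\Bigl(z+\frac1z\Bigr).
\]
\end{Example}
\begin{Example}
  Let $\wp$ belong to the lattice $\ZZ[i]$, let $p\equiv3\pmod4$ be a prime,
  and define $h$ by $h(\wp(u))=\wp(pu)^2$. Multiplication by $p$ is a product
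  of two isogenies of degree $p$, so $h$ has a decomposition with degrees
  $(2,p,p)$. On the other hand $h=B\circ z^2$, where $B$ is a Latt\`es map of
  degree $p^2$. It is indecomposable, because $i$ acts irreducibly on
  $\ZZ[i]/p\ZZ[i]$. This gives (f) with $q=2$. For $q=3$ take $\wp(pu)^3$ on
  the hexagonal lattice, with an odd prime $p\equiv2\pmod3$.
\end{Example}

\end{document}
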